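\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{remark}[equation]{Remark}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hfill$\square$\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
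\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Graded Lie algebras with enough automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the finitely generated, graded-simple, $\Z$-graded complex Lie
algebras with finite dimensional components that are generated by their
ad-locally finite elements. They are the derived Kac--Moody algebras of
indecomposable generalized Cartan matrices, taken modulo the centre, and the
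Lie algebras of polynomial vector fields preserving a volume form or a
symplectic form. No growth condition and no invariant bilinear form is assumed.
We give applications to automorphism groups and to multiloop algebras.
\end{abstract}

\section{Introduction}

The automorphism groups of symmetrizable Kac--Moody algebras \cite{PK}, of
toroidal Lie algebras \cite{P} and of toroidal Lie superalgebras \cite{GP} were
all found by one method. One begins with the automorphisms obtained by
integrating inner derivations, and then uses a conjugacy theorem to control the
others. This article answers the converse question: which simple graded Lie
algebras have enough automorphisms of this kind?

Following Kac \cite{K3}, we call a Lie algebra {\it integrable} if it is
generated by the elements $x$ for which $\ad x$ is locally finite. These are the
elements whose inner derivations can be exponentiated. Our main result
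(Theorem \ref{main}) is the following.

\medskip
{\it Let $L=\bigoplus_{n\in\Z}L_n$ be a finitely generated graded-simple complex
Lie algebra with $\dim L_n<\infty$ for all $n$. Then $L$ is integrable if and
only if it is isomorphic either to the derived algebra, modulo its centre, of
the Kac--Moody algebra of an indecomposable generalized Cartan matrix, or to one
of the Cartan type algebras $S_n$, $H_{2m}$.}
\medskip

The Killing--Cartan classification thus extends to infinite dimension, with
integrability in place of finite dimensionality. Every indecomposable
generalized Cartan matrix occurs, symmetrizable or not. It follows that, when
$L_0\ne0$, the algebras on this list are the only ones on which the automorphism
group acts irreducibly (Corollary \ref{irr}). We also obtain a multiloop
realization for a class of integrable $\Z^n$-graded algebras (Corollary
\ref{multi}).

The earlier classifications of simple graded Lie algebras restrict the growth of
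$\dim L_n$. This is so in the work of Kac \cite{K1}, in Mathieu's classification
of all such algebras of polynomial growth \cite{M}, and in the recent work on
superconformal algebras \cite{CLY}. Kac--Moody algebras of indefinite type lie
outside that range. The characterizations of affine algebras in \cite{ABGP} and
of generalized Kac--Moody algebras in \cite{B} start from an invariant form, a
diagonalizable Cartan subalgebra and conditions on the roots. Here we assume none
of these, and we know of no earlier classification in this generality.

The main case is that of a grading which is infinite in both directions. The
difficulty is that a locally finite element need not be homogeneous, and its
homogeneous components need not be locally finite. So it is not clear at the
outset that $L$ contains a single copy of $\fsl_2$. We first show that locally
finite elements stabilize many subspaces commensurable with $L_{\ge0}$ (\S3).
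They therefore act locally finitely on the semi-infinite wedge space of $L$. From
this space we extract a highest weight module and a variety $Y$ of vectors in it
(\S4). The key step is to prove that the weight vectors in $Y$ are extremal. The
curves that join them then yield the $\fsl_2$-triples, the Weyl group and the
Chevalley generators (\S5).

Several tools are borrowed. The wedge representation is that of \cite{KP}. The
variety $Y$ is modelled on Kostant's cone of highest weight vectors. The idea of
applying Borel's fixed point theorem to that cone is due to Peterson and Kac
\cite{PK}, who work in a given symmetrizable Kac--Moody algebra and use its
Casimir operator. Gradings that are finite in one direction are handled by
Mathieu's theorem.

\section{Notation and conventions}

The base field is $\C$. A {\it graded Lie algebra} is a Lie algebra
$L=\bigoplus_{n\in\Z}L_n$ with $[L_m,L_n]\subseteq L_{m+n}$ and $\dim L_n<\infty$.
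It is {\it graded-simple} if it is not abelian and has no graded ideals other
than $0$ and $L$. It is {\it two-sided} if $L_n\neq0$ for infinitely many $n$ of
each sign. Symbols such as $L_{\geq n}$ and $L_{[a,b]}$ denote the corresponding
sums of components. If $M$ is a graded space with finite dimensional components,
$M^*$ is its graded dual and $\widehat M$ is the product of its components.

An element $x\in L$ is {\it locally finite} if $\ad x$ is. The span of the locally
finite elements is stable under $\Aut(L)$. Differentiating $\exp(t\ad x)$ shows
that it is a subalgebra. An integrable Lie algebra is therefore {\it spanned} by
its locally finite elements.

Two families of algebras will appear.

\medskip
{\bf Kac--Moody type.} For an indecomposable generalized Cartan matrix $A$, let
$\fg(A)$ be the Kac--Moody algebra as defined in \cite[\S1.3]{K2}. We put
$\cL(A)=\fg'(A)/\fc$, where $\fg'(A)$ is the derived algebra and $\fc$ is its
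centre. This is a finite dimensional simple Lie algebra if $A$ is of finite type,
and a (possibly twisted) loop algebra if $A$ is affine. The Chevalley generators
are locally nilpotent, so $\cL(A)$ is integrable.

\medskip
{\bf Cartan type.} We write $W_n$ for the Lie algebra of polynomial vector fields
on $\C^n$. Its subalgebras of divergence free, Hamiltonian and contact fields are
$S_n$ $(n\geq3)$, $H_{2m}$ $(n=2m)$ and $K_{2m+1}$ $(n=2m+1)$. Their integrability
is settled in the Appendix.

\medskip
Throughout \S\S3--5, {\it $L$ is finitely generated, graded-simple, two-sided and
integrable}. Its centre is zero, and we identify $L$ with $\ad L$.

\section{Structure of $L$ with respect to a maximal torus}

\begin{lemma}\label{gen}
If $L_{[-c,c]}$ generates $L$, then $L_{[1,c]}$ generates $L_{>0}$ and
$L_{[-c,-1]}$ generates $L_{<0}$.
\end{lemma}
\begin{pf}
Let $N^+$ and $N^-$ be the subalgebras generated by $L_{[1,c]}$ and $L_{[-c,-1]}$.
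Induction on the length of a bracket gives
$[L_{[-c,c]},N^+]\subseteq N^++L_{[-c,0]}$, and similarly for $N^-$. So
$N^-+L_0+N^+$ contains the generators and is stable under them.
\end{pf}

Since $L$ is finitely generated, its degree preserving automorphisms form a linear
algebraic group, whose Lie algebra consists of the derivations of degree $0$. Fix
a maximal torus $T$ of this group, with Lie algebra $\ft$. It contains the central
cocharacter $d_0$ that defines the grading. The nonzero weights of $T$ on $L$ will
be called {\it roots}. The centralizer of a maximal torus is the direct product of
the torus and a unipotent group. Hence
\[
L^T+\ft=\ft\oplus\fn_0,
\]
where $\fn_0$ is a nilpotent Lie algebra that commutes with $\ft$ and acts
nilpotently on each component of $L$.

By Lemma \ref{gen}, the roots $\beta$ occurring in $L_n$ for $n\neq0$ satisfy
$\|\beta\|\leq\mathrm{const}\cdot|n|$. Choose a cocharacter on which none of the
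finitely many roots occurring in $L_0$ vanishes, and add to it a large multiple of
$d_0$. We get a cocharacter $d$ with the following properties: no root vanishes on
$d$; $\beta(d)$ has the sign of $\beta(d_0)$ whenever $\beta(d_0)\neq0$; and the
eigenspaces of $d$ are finite dimensional.

{\it Until the end of \S5 we grade $L$ by $d$.} Thus $L_0=L^T$, the grading is
two-sided, and $0$ and $L$ are the only $T$-stable ideals. We fix $c$ such that
$L_{[-c,c]}$ generates $L$. A root $\beta$ is {\it positive} if $\beta(d)>0$.

\begin{lemma}\label{window}
Let $x\in L$ be locally finite and let $N\geq0$. There are $M\geq N$ and
$\ad x$-stable subspaces $E_1,E_2$ such that
\[
L_{\geq M}\subseteq E_1\subseteq L_{\geq N},\qquad
L_{\geq-N}\subseteq E_2\subseteq L_{\geq-M}.
\]
The same holds with the grading reversed.
\end{lemma}
\begin{pf}
Say $x\in L_{[-r,r]}$. For $K\geq0$, let $E(K)$ be the sum of $L_{\geq-K}$ and a
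finite dimensional $\ad x$-stable subspace containing $L_{[-K,-K+r]}$. Then $E(K)$
is $\ad x$-stable and its degrees are bounded below. We take $E_2=E(N)$.

Next, the elements of $L$ that commute with $L_{\leq-n}$ for some $n$ form a
$T$-stable ideal $Z$. If $Z=L$, then $L_{\leq-n}$ is central for large $n$, which
is impossible since $L$ is two-sided. So $Z=0$.

Choose $M_0$ with $E(0)\subseteq L_{\geq-M_0}$, and put
\[
J_K=\{y\in L\mid [y,E(K)]\subseteq E(0)\}.
\]
This subspace is $\ad x$-stable and contains $L_{\geq M}$ for large $M$. It
suffices to show that $J_K\subseteq L_{\geq N}$ for some $K\geq c$. Let
$y_j\in L_j$ be the lowest component of a nonzero $y\in J_K$. Then $[y_j,L_n]=0$
for $-K\leq n<-M_0-j$. If $j<-M_0-c$, this makes $y_j$ central, which is absurd. If
$-M_0-c\leq j<N$, then $y_j$ commutes with $L_n$ for $-K\leq n<-M_0-N$. The space
$L_{[-M_0-c,N]}$ is finite dimensional and meets $Z$ trivially, so for large $K$ it
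contains no such nonzero element.
\end{pf}

\section{Some representations attached to $L$}

\subsection{The Lie algebra $\fg$ and the module $\cF$}

Let $\cF=\bigwedge L_{<0}\otimes\bigwedge (L_{\geq0})^*$. It is graded, its degrees
are bounded above, and its components are finite dimensional. It is an irreducible
module for the Clifford algebra of $L\oplus L^*$. We write $\varepsilon(a)$ and
$\iota(\varphi)$ for the operators given by $a\in L$ and $\varphi\in L^*$. Those
with $a\in L_{\geq0}$ or $\varphi\in(L_{<0})^*$ are contractions, and those with
$a\in L_{<0}$ or $\varphi\in(L_{\geq0})^*$ are exterior multiplications. If $X$ is
a finite sum of homogeneous operators on $L$, then normal ordering gives an
operator $\widehat X$ on $\cF$ with
\[
[\widehat X,\varepsilon(a)]=\varepsilon(Xa),\qquad
[\widehat X,\iota(\varphi)]=-\iota(\varphi\circ X),
\]
and these conditions determine $\widehat X$ up to a scalar summand \cite{KP}.

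Let $\fg$ be the Lie algebra of all such lifts of elements of
$L+\ft\subseteq\Der L$. It is a central extension of $L+\ft$ by $\C\one$, where
$\one$ is the identity of $\cF$. Operators of degree $0$ act on $\cF$ in the
natural way, so
\[
\fg=\fn^-\oplus\fh\oplus\fn^+,\qquad \fh=\fa\oplus\fn_0,\qquad
\fa=\C\one\oplus\ft.
\]
Here $\fn^+$ and $\fn^-$ are the sums of the positive and of the negative root
spaces $\fg_\beta$. They map isomorphically onto $L_{>0}$ and $L_{<0}$. We put
$\fb=\fh\oplus\fn^+$. All weights are taken with respect to $\fa$, and are extended
to $\fh$ by $0$ on $\fn_0$. We let $\fa_\R$ be the real span of $\one$ and the
cocharacters of $T$. An element of $\fa_\R$ is {\it generic} if no nontrivial
character of $T$ vanishes on it.

Let $\cX\subseteq\fg$ be the union of $\fa$ and the set of lifts of locally finite
elements of $L$. Since $L$ is integrable, {\it $\cX$ spans $\fg$}.

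\begin{lemma}\label{fock}
Every $x\in\cX$ acts locally finitely on $\fg$, on $\cF$ and on $\cF^*$.
\end{lemma}
\begin{pf}
This is clear for $\fg$, and for $x\in\fa$. Otherwise take $E_1,E_2$ as in Lemma
\ref{window}, and let $E_2^\perp\subseteq L^*$ be the annihilator of $E_2$. The
common kernel of $\varepsilon(E_1)$ and $\iota(E_2^\perp)$ in $\cF$ is $x$-stable.
It lies in $\bigwedge L_{[-M,-1]}\otimes\bigwedge(L_{[0,M]})^*$, so it is finite
dimensional. It contains any given vector once $N$ is large. For $\cF^*$, use the
transposed operators and the reversed grading.
\end{pf}

\subsection{The module $V$}

Let $\cC$ be the class of subquotients of the $\fg$-modules $\cF^{\otimes n}$,
$n\geq1$. It is closed under tensor products and subquotients. The elements of
$\cX$ act locally finitely on every module in $\cC$ and on its graded dual. So the
group $G$ generated by the operators $\exp x$, $x\in\cX$, acts on all these modules
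and on $\fg$, and the actions are compatible. Since $\cX$ spans $\fg$, a $G$-stable
subspace of such a module is a submodule.

An irreducible module in $\cC$ has a unique line killed by $\fn^+$, namely its top
component. The weight of this line is its {\it highest weight}. We call a module
{\it trivial} if every root vector acts on it as $0$.

\begin{lemma}\label{class}
(i) A nontrivial module in $\cC$ is faithful.

(ii) The class $\cC$ contains a nontrivial irreducible module.

(iii) Every weight of a module in $\cC$ lies in the span of the highest weights of
the irreducible modules in $\cC$.
\end{lemma}
\begin{pf}
(i) The kernel is an ideal. If it contains a nonzero root vector, then its image in
$L+\ft$ contains $L$, and the module is trivial. Otherwise it lies in $\fh$ and
commutes with all root vectors. As these generate $L$, the kernel lies in $\C\one$.
But $\one$ acts as a positive integer.

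(ii) The root vectors generate an ideal $\fg^\flat$ of $\fg$, which is a perfect
and finitely generated Lie algebra. We have $\fg=\fg^\flat+\fh$. As $\cF$ is
faithful, there is a finite dimensional $\fh$-stable subspace $M_0\subseteq\cF$
with $\fg^\flat M_0\neq0$. Let $M=U(\fg^\flat)M_0$ and $M'=\fg^\flat M$. The
$\fg$-module $M'$ is generated by the spaces $xM_0$, where $x$ runs over a finite
generating set of $\fg^\flat$. So it has an irreducible quotient. This quotient is
nontrivial, because $\fg^\flat M'=M'$ by perfectness.

(iii) Choose a basis $m_1,m_2,\dots$ of the module, made of weight vectors, such
that every initial segment spans a $\fb$-stable subspace. If $m_i$ has weight
$\nu_i$, then $m_1\wedge\dots\wedge m_s$ is a $\fb$-eigenvector in the $s$th tensor
power. So $\nu_1+\dots+\nu_s$ is a highest weight for every $s$.
\end{pf}

Fix irreducible modules $V_1,\dots,V_r$ in $\cC$, with $V_1$ nontrivial, whose
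highest weights $\Lambda_j$ span the space in Lemma \ref{class}(iii). Let $v_j$ be a
highest weight vector of $V_j$, and put
\[
V=V_1\otimes\dots\otimes V_r,\qquad v=v_1\otimes\dots\otimes v_r,\qquad
\Lambda=\Lambda_1+\dots+\Lambda_r.
\]
The module $V$ is faithful, so its weights span $\fa^*$. The {\it depth} of a vector
of weight $\nu$ is $(\Lambda-\nu)(d)$. Let $v^*\in V^*$ be the coefficient of $v$.
Let $\fp\supseteq\fb$ be the stabilizer of $\C v$ in $\fg$.

\begin{lemma}\label{tri}
We have $[\fp,\fp]\cap\fh\subseteq\fn_0$. Every irreducible subquotient of the
$\fp$-module $V$ is one dimensional.
\end{lemma}
\begin{pf}
The algebra $\fp$ stabilizes each $\C v_j$, so every $\Lambda_j$ vanishes on
$[\fp,\fp]\cap\fh$. By Lemma \ref{class}(iii), so does every weight of $V$. This
proves the first claim. An irreducible subquotient contains a $\fb$-eigenvector, of
weight $\nu$ say. It is then the unique irreducible quotient of
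$U(\fp)\otimes_{U(\fb)}\C_\nu$. By the first claim $\nu$ extends to a character of
$\fp$, and this character is that quotient.
\end{pf}

We record one consequence of the irreducibility of the $V_j$:
\begin{equation}\label{simul}
\parbox{0.84\textwidth}{\it Given nonzero $z_j\in V_j$ and $\varphi_j\in V_j^*$,
there is $g\in G$ with $\varphi_j(gz_j)\neq0$ for all $j$.}
\end{equation}
Indeed, each condition can be met separately. So for suitable
$x_1,\dots,x_N\in\cX$ all the functions
$\varphi_j(\exp(t_1x_1)\cdots\exp(t_Nx_N)z_j)$ are nonzero entire functions on
$\C^N$, and their product is nonzero.

\subsection{The cone $\Omega$}

Let $\Omega$ be the set of $\rho\in\fa_\R$ such that, for every real $a$, only
finitely many weights $\nu$ of $V$ satisfy $\nu(\rho)\geq a$. It is a convex cone.
Since $\fn^-$ is generated by finitely many root vectors, $d$ has a neighbourhood
that lies in $\Omega$ and on which no root vanishes. For $\rho,\rho'\in\Omega$ we
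put
\[
\fn(\rho,\rho')=\bigoplus_{\beta(\rho)>0>\beta(\rho')}\fg_\beta .
\]

\begin{lemma}\label{cross}
Let $\rho,\rho'\in\Omega$. Only finitely many roots $\beta$ satisfy
$\beta(\rho)\geq0\geq\beta(\rho')$. The subalgebra $\fn(\rho,\rho')$ is finite
dimensional, and its elements act locally nilpotently on $V$ and on $\fg$.
\end{lemma}
\begin{pf}
Let $V_{(N)}$ be the span of the vectors of depth at most $N$. Choose $N$ such that
no nonzero element of $\fg_{[-c,-1]}$ kills $V_{(N)}$. We claim that no nonzero
element of $\fn^-$ kills $V_{(N)}$. The annihilator of $V_{(N)}$ in $\fg$ is stable
under $\ad\fb$. If it meets $\fn^-$, let $a$ be a root vector in the intersection
of largest degree. This degree is less than $-c$, so $a$ commutes with
$\fg_{[1,c]}$ by maximality, and hence with $\fn^+$. Then $a$ generates an ideal
contained in $\fn^-$, a contradiction. In the same way, after enlarging $N$, no
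nonzero element of $\fn^+$ kills the subspace $(V_{(N)})^*$ of $V^*$.

Let $\beta(\rho)\geq0\geq\beta(\rho')$. If $\beta$ is negative, then $\nu+\beta$ is
a weight of $V$ for some weight $\nu$ of $V_{(N)}$, and
$(\nu+\beta)(\rho)\geq\nu(\rho)$. If $\beta$ is positive, then $\nu-\beta$ is a
weight of $V$ for some such $\nu$, and $(\nu-\beta)(\rho')\geq\nu(\rho')$. As
$\rho,\rho'\in\Omega$, only finitely many $\beta$ are possible.

High powers of an element of $\fn(\rho,\rho')$ make the $\rho$-values of the
weights large and positive, and their $\rho'$-values large and negative. So they
kill any given vector of $V$ and, by what was just proved, of $\fg$.
\end{pf}

Let $\Omega^\circ$ be the interior of $\Omega$. Each of its points has a
neighbourhood which is the convex hull of finitely many points of $\Omega$. By
Lemma \ref{cross}, {\it the root hyperplanes are locally finite in $\Omega^\circ$}.

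\subsection{The variety $Y$}

Put $C_n=U(\fg)v^{\otimes n}\subseteq V^{\otimes n}$ and $C=C_1$, and define
\[
Y=\{z\in V\setminus\{0\}\mid z^{\otimes n}\in C_n\text{ for all }n\geq1\}.
\]
We shall use the following properties of $Y$.
\begin{itemize}
\item It meets every finite dimensional subspace in a set that is Zariski closed
away from $0$.
\item It is stable under $\exp x$ whenever $x\in\fg$ acts locally finitely on $C$.
In particular it is $G$-stable, and so it spans $C$.
\item Let $z\in Y$ and let $\rho$ be generic. Then the weight components of $z$
with the highest and with the lowest value of $\rho$ lie in $Y$. Indeed, they are
limits of multiples of $\exp(t\rho)z$.
\item Every $z\in Y$ is a pure tensor $z_1\otimes\dots\otimes z_r$. Indeed, the
involution of $V\otimes V$ that exchanges the two copies of $V_j$ fixes $C_2$
pointwise, and so fixes $z\otimes z$.
\end{itemize}

\begin{lemma}\label{cone}
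Let $\Sigma$ be a set of characters of $T$ that is closed under addition. Let
$z\in Y$ be the sum of $v$ and vectors of positive depth with weights in
$\Lambda+\Sigma$. Then in $\widehat V$ we have
\[
z=\exp(x_1)\exp(x_2)\exp(x_3)\cdots v,
\]
where $x_m\in\fg_{-m}$ is a sum of root vectors with roots in $\Sigma$.
\end{lemma}
\begin{pf}
We allow $z$ to lie in $\widehat V$, with $z^{\otimes n}\in\widehat C_n$ for all
$n$. This condition is preserved by $\exp x$ for $x\in\fn^-$. Suppose that
$z=v+z_m+\cdots$, where $z_m$ has depth $m\geq1$ and the omitted terms are deeper.
It suffices to show that $z_m=x_mv$ for some $x_m\in\fg_{-m}$. For we may then
discard the components of $x_m$ outside $\Sigma$, replace $z$ by $\exp(-x_m)z$, and
continue.

Take $n\geq m$. The component of depth $m$ of $z^{\otimes n}$ is
\[
\sum_{a=1}^n v^{\otimes(a-1)}\otimes z_m\otimes v^{\otimes(n-a)}=u\,v^{\otimes n}
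\]
for some $u\in U(\fn^-)$ of degree $-m$. Choose a graded complement $P$ of
$\fp\cap\fn^-$ in $\fn^-$. By the Poincar\'e--Birkhoff--Witt theorem we may take
$u$ to be a combination of ordered monomials in a basis of $P$. Let $j\leq m$ be
the greatest length of these monomials. Consider the part of $uv^{\otimes n}$ in
which exactly the first $j$ factors have positive depth. It is a nonzero multiple
of the image of the symbol of $u$ under the map $S^jP\to V^{\otimes j}$ induced by
the injection $x\mapsto xv$. So it is nonzero. The left side above has no such part
when $j\geq2$. Hence $u\in P$ and $z_m=uv$.
\end{pf}

\begin{proposition}\label{extremal}
Let $y\in Y$ be a weight vector of weight $\mu$. Then there is $\rho_y\in\Omega$
such that $\nu(\rho_y)<\mu(\rho_y)$ for every weight $\nu\neq\mu$ of $V$. Moreover
$\dim V_\mu=1$.
\end{proposition}
\begin{pf}
Let $\widehat\fg=\fb\oplus\prod_{n<0}\fg_n$. Give $\widehat\fg$ and $\widehat V$
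the topology in which the elements of very negative degree are small. Then
$\widehat\fg$ acts on $\widehat V$. The group $G$ acts continuously on $\widehat V$,
because this space is the full dual of $V^*$.

The group $G$ also acts continuously on $\widehat\fg$. To see this, let $g\in G$ and
$N\geq1$. By Lemma \ref{window} for the reversed grading, if $M$ is large and
$a\in\fg_{\leq-M}$, then $g(a)=a'+\kappa\one$ with $a'\in\fg_{\leq-N}$. The scalar
$\kappa$ is a fixed multiple of $\langle g^{-1}v^*,a\,g^{-1}v\rangle$. This
vanishes for large $M$, since $g^{-1}v^*\in V^*$.

By \eqref{simul} there is $g\in G$ such that $gy$ has a nonzero $v$-component. After
rescaling $y$, Lemma \ref{cone} gives $gy=uv$, where $u$ is a convergent product of
exponentials of elements of $\fn^-$. Then $\gamma=g^{-1}u$ acts by compatible
homeomorphisms on $\widehat V$ and $\widehat\fg$, and $\gamma v=y$.

Let $\fp_y$ be the stabilizer of $\C y$ in $\fg$. Since $y$ is a weight vector,
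$\fp_y$ contains $\fa$, and its closure is the stabilizer of $\C y$ in
$\widehat\fg$. So $\gamma$ maps the closure of $\fp$ onto that of $\fp_y$. A closed
$d$-stable subspace of $\widehat V$ is the product of its homogeneous components.
Hence $\gamma$ induces an isomorphism from the lattice of $\fp$-submodules of $V$
to the lattice of $\fp_y$-submodules of $V$, and it identifies the completions of
corresponding subquotients. By Lemma \ref{tri}, every irreducible subquotient of
the $\fp_y$-module $V$ is one dimensional.

Let $\rho_y$ be the $\fa$-component of $\gamma(d)$. On a one dimensional
$\fp_y$-subquotient of weight $\nu$, the element $\gamma(d)$ acts by $\nu(\rho_y)$.
This number is therefore the eigenvalue of $d$ on the corresponding
$\fp$-subquotient. For any $N$, the $\fp_y$-module $V$ has a finite filtration in
which each factor either is irreducible or has no vectors of depth at most $N$.
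(One argues by induction on the dimension in these depths, as in
\cite[Lemma 9.6]{K2}.) Transporting these filtrations by $\gamma^{-1}$ gives
\[
\sum_{\nu(\rho_y)=a}\dim V_\nu\ \leq\ \dim\{z\in V\mid dz=az\}
\qquad\text{for all }a\in\C .
\]
The eigenvalues of $d$ on $V$ are integers of finite multiplicity. The largest is
$\Lambda(d)$, and it is simple. So $\rho_y\in\Omega$. Finally
$\gamma(d)y=\Lambda(d)y$, so $\mu(\rho_y)=\Lambda(d)$.
\end{pf}

\section{Some subalgebras of $\fg$}

\subsection{The subalgebras $\fs_\alpha$}

Let $\beta$ be a root that takes both signs on $\Omega$, and put
$\fg_{(\beta)}=\bigoplus_{t\in\Q}\fg_{t\beta}$, where $\fg_0=\fh$. By Lemma
\ref{cross} this Lie algebra is finite dimensional, and it is spanned by elements
that act locally finitely on $\fg$ and on $V$. So it acts locally finitely on both.

Suppose that $\fg_{(\beta)}$ is not solvable. By \cite{Mo} it has an $\fa$-stable
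Levi subalgebra $\fs$. The algebra $\fs\cap\fh$ is the centralizer of a toral
algebra of derivations of $\fs$, and it is nilpotent. So it is a Cartan subalgebra
of $\fs$. Its roots are restrictions of multiples of $\beta$, hence
$\fs\simeq\fsl_2$. Thus $\fs$ has a standard basis $e_\alpha\in\fg_\alpha$,
$h_\alpha$, $f_\alpha\in\fg_{-\alpha}$, for a unique positive root
$\alpha\in\Q\beta$. We call $\alpha$ a {\it positive real root}, and fix one such
$\fs=\fs_\alpha$.

The element $h_\alpha\in\fh$ acts semisimply on $V$ with integer eigenvalues, so
$h_\alpha\in\fa_\R$. The operator
$\tilde s_\alpha=\exp(e_\alpha)\exp(-f_\alpha)\exp(e_\alpha)$ acts on $\fg$ and on
$V$. It preserves $Y$, and it induces on $\fa$ the reflection
$s_\alpha(\rho)=\rho-\alpha(\rho)h_\alpha$. So $s_\alpha$ preserves $\Omega$ and
permutes the weights of $V$. Below, $\tilde w$ denotes a product of operators
$\tilde s_\alpha$, and $w$ the corresponding product of reflections. Since
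$[\fp,\fp]\cap\fa=0$ by Lemma \ref{tri},
\begin{equation}\label{moves}
\text{\it the line $\C\tilde wv$ is not stable under any $\fs_\alpha$.}
\end{equation}

\begin{lemma}\label{climb}
Let $y\in Y$ be a weight vector of weight $\mu\neq\Lambda$. Then $\mu(h_\alpha)<0$
for some positive real root $\alpha$, and $y\in\C\tilde wv$ for some $\tilde w$.
\end{lemma}
\begin{pf}
We use induction on the depth. The vector $y$ is a pure tensor, and one of its
factors is not a highest weight vector. So $xy\neq0$ for some $x\in\fg_\beta$ with
$\beta$ positive. Let $y'=x^Ny$ be the last nonzero term of $y,xy,x^2y,\dots$. It is
a limit of multiples of $\exp(tx)y$, so $y'\in Y$. Its weight is
$\mu'=\mu+N\beta$. By induction $y'\in\C\tilde wv$ for some $\tilde w$, possibly the
identity.

By Proposition \ref{extremal} we have $\beta(\rho_y)<0$, so $\beta$ takes both
signs on $\Omega$. Apply Lemma \ref{cone} to a multiple of $\tilde w^{-1}\exp(x)y$,
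with $\Sigma$ the set of negative integer multiples of $w^{-1}\beta$. It shows that
$\exp(x)y$, and hence $y$, lies in $U(\fg_{(\beta)})y'$. So $y$ and $y'$ generate the
same finite dimensional $\fg_{(\beta)}$-module. Both survive in any irreducible
quotient of it, and their weights differ. Therefore $\fg_{(\beta)}$ is not solvable.
Let $\alpha\in\Q\beta$ be the positive real root.

By Proposition \ref{extremal}, $\mu$ and $\mu'$ are the two extreme weights of $V$
on the line $\mu+\Q\alpha$. The reflection $s_\alpha$ reverses this line, so
$s_\alpha\mu=\mu'$. Hence $\mu(h_\alpha)<0$. Since $\dim V_\mu=1$, we also get
$y\in\C\tilde s_\alpha\tilde wv$.
\end{pf}

Let $D$ be the set of $\rho\in\Omega^\circ$ on which all positive real roots are
positive. It contains a neighbourhood of $d$. We call a positive real root $\alpha$
{\it simple} if there is $\sigma\in\Omega^\circ$ such that
\begin{itemize}
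\item the roots that vanish at $\sigma$ are exactly those proportional to $\alpha$,
and
\item all other positive real roots are positive at $\sigma$.
\end{itemize}
Denote the simple roots by $\alpha_i$, $i\in I$. We abbreviate $e_{\alpha_i}$ to
$e_i$, and use $f_i$, $h_i$, $\fs_i$, $s_i$, $\tilde s_i$ in the same way.

\begin{lemma}\label{simple}
(i) If $\rho\in D$ is generic, then $\nu(\rho)<\Lambda(\rho)$ for every weight
$\nu\neq\Lambda$ of $V$.

(ii) Every weight vector in $Y$ is a multiple of
$\tilde s_{i_1}\cdots\tilde s_{i_l}v$ for some $i_1,\dots,i_l\in I$.
\end{lemma}
\begin{pf}
(i) Let $\mu$ be the weight of $V$ at which $\rho$ is largest. By \eqref{simul},
some vector $gv$ with $g\in G$ has a nonzero component of weight $\mu$. This
component lies in $Y$. If $\mu\neq\Lambda$, Lemma \ref{climb} gives a positive real
root $\alpha$ with $(s_\alpha\mu)(\rho)>\mu(\rho)$, a contradiction.

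(ii) Let $y=\tilde wv$ have weight $\mu\neq\Lambda$, and let $\rho\in D$ be generic.
The maximum of $w\rho$ on the weights of $V$ is attained at $\mu$. So $w\rho\notin D$
by (i). Join $w\rho$ to a point $\rho'$ near $d$ by a segment. Since the root
hyperplanes are locally finite, we may choose $\rho'$ so that the segment crosses
them one at a time. Starting from $\rho'$, the first positive real root to vanish on
the segment is a simple root $\alpha_i$, and $\alpha_i(w\rho)<0$. Hence $f_iy=0$. By
\eqref{moves} we get $\mu(h_i)<0$. So $\tilde s_i^{-1}y$ has smaller depth than $y$,
and we conclude by induction.
\end{pf}

\subsection{The subalgebra $\fq$}

Let $\fq$ be the set of elements of $\fp$ that act locally finitely on $C$. It
contains $\fh$. By Lemma \ref{simple}(i), it contains $\fg_\beta$ whenever
$\beta(\rho)>0$ for some generic $\rho\in D$.

Fix a generic $\rho\in D$. For a weight $\mu$, let $Y^\rho_\mu$ be the set of
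$z\in Y$ whose weight component with the lowest value of $\rho$ has weight $\mu$.
The span of $Y^\rho_\mu$ is finite dimensional, since $\rho\in\Omega$.

\begin{lemma}\label{cells}
(i) Let $z\in Y^\rho_\mu$, with lowest component $y$. Then $y\in\C\tilde wv$, where
$\tilde w$ is a product of the $\tilde s_i$, and $z=uy$, where $u$ is a finite
product of exponentials of elements of $\fn(\rho,w\rho)$.

(ii) The set $\fq$ is the common stabilizer in $\fg$ of the spans of the sets
$Y^\rho_\mu$. In particular it is a subalgebra containing $\fb$.
\end{lemma}
\begin{pf}
(i) The first claim is Lemma \ref{simple}(ii). For the second, apply Lemma
\ref{cone} to a multiple of $\tilde w^{-1}z$, with
$\Sigma=\{\beta\mid\beta(w^{-1}\rho)>0>\beta(\rho)\}$. The product is finite by
Lemma \ref{cross}.

(ii) Keep the notation of (i). The module $U(\fp)z$ is $\fa$-stable, so it contains
$y$. Since $\fn(\rho,w\rho)\subseteq\fp$, we get $U(\fp)z=U(\fp)y$. By Lemma
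\ref{tri}, any irreducible quotient of this module is one dimensional, and it has
weight $\mu$ because $y$ generates it. So $U(\fp)z$ determines $\mu$.

If $x\in\fq$, then $\exp(tx)z$ lies in $Y$ and generates the same $\fp$-module as
$z$. Hence $\exp(tx)$ preserves $Y^\rho_\mu$, and $x$ preserves its span.
Conversely, these spans are finite dimensional, their sum is $C$, and one of them is
$\C v$. So an element that preserves all of them lies in $\fq$.
\end{pf}

For $i\in I$, let $F_i=U(\fs_i)v$. By \eqref{moves} it is an irreducible
$\fs_i$-module of dimension at least $2$. Put $\fk_i=\{x\in\fq\mid xF_i=0\}$.

\begin{lemma}\label{parab}
(i) The radical of $\fg_{(\alpha_i)}$ acts on $F_i$ by scalars, and
$\fq F_i\subseteq F_i$.

(ii) We have $\fq=\C e_i+\C h_i+\C\one+\fk_i$ and $[\fs_i,\fk_i]\subseteq\fk_i$. In
particular $\fq+\C f_i$ is a subalgebra.
\end{lemma}
\begin{pf}
(i) Let $\sigma$ be as in the definition of a simple root. It is a limit of generic
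points of $D$. So the largest eigenvalue of $\sigma$ on $V_j$ is $\Lambda_j(\sigma)$,
by Lemma \ref{simple}(i). The corresponding eigenspace is finite dimensional. Since
$V_j$ is irreducible, the Poincar\'e--Birkhoff--Witt theorem shows that this
eigenspace is irreducible under the centralizer $\fg_{(\alpha_i)}$ of $\sigma$. So
the radical of $\fg_{(\alpha_i)}$ acts on it by scalars. The tensor product of these
eigenspaces contains $F_i$, which gives the first claim.

Now take a generic $\rho$ close to $\sigma$ with $\alpha_i(\rho)>0$. Then
$\rho\in D$. The point $s_i\rho$ is also close to $\sigma$, so
$\fn(\rho,s_i\rho)\subseteq\fg_{(\alpha_i)}$. By Lemma \ref{cells}(i), the set
$Y^\rho_{s_i\Lambda}$ lies in $F_i$. It contains the vectors
$\exp(te_i)\tilde s_iv$, so it spans $F_i$. Now use Lemma \ref{cells}(ii).

(ii) A weight vector of $\fq$ that acts nontrivially on $F_i$ lies in
$\fg_{(\alpha_i)}$. By (i) it acts as an element of $\fs_i+\C\one$ that stabilizes
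$\C v$. This gives the decomposition of $\fq$. The subspace $\fk_i$ consists of all
elements of $\fg$ that kill $F_i$ and act locally finitely on $C$. This description
is invariant under $\exp(te_i)$ and $\exp(tf_i)$. So $\fk_i$ is $\fs_i$-stable.
\end{pf}

Let $\fe$ and $\ff$ be the subalgebras generated by the $e_i$ and by the $f_i$.

\begin{proposition}\label{span}
We have $\fg=\ff+\fq$.
\end{proposition}
\begin{pf}
By Lemma \ref{parab}(ii), $[f_i,\fq]\subseteq\fq+\C f_i$. Induction on the length of
a bracket gives $[\fq,\ff]\subseteq\ff+\fq$. So $\fg_1=\ff+\fq$ is a subalgebra. It
contains every $\fs_i$, so it is stable under the $\tilde s_i$.

Let $x\in\cX$. The Zariski closure of $\exp(\C x)$, acting on the finite dimensional
space $\C[x]v$, is a connected commutative algebraic group. By Borel's theorem it
has a fixed point in the closure of the orbit of the line $\C v$. So $x$ stabilizes
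$\C z$ for some $z\in Y$. Write $\C z=\C u\tilde wv$ as in Lemma \ref{cells}(i). The
element $(u\tilde w)^{-1}(x)$ stabilizes $\C v$ and acts locally finitely on $C$, so
it lies in $\fq$. The automorphism $u$ preserves $\fg_1$, because
$\fn(\rho,w\rho)\subseteq\fq$. Hence $x\in\fg_1$. Since $\cX$ spans $\fg$, we are
done.
\end{pf}

\subsection{The ideal $\fr$}

The arguments from Lemma \ref{tri} onward apply equally to the reversed grading and
the module $V^*=V_1^*\otimes\dots\otimes V_r^*$, with $v^*$ in place of $v$. The
cones $\Omega$ and $D$ are then replaced by their negatives. So the simple roots
become the $-\alpha_i$, and we may keep the same algebras $\fs_i$. We obtain
subalgebras $\fq^\op\supseteq\fh\oplus\fn^-$ and $\fk_i^\op\subseteq\fq^\op$. Here
$\fq^\op$ stabilizes $\C v^*$, each $\fk_i^\op$ is $\fs_i$-stable, each
$\fq^\op+\C e_i$ is a subalgebra, and $\fg=\fe+\fq^\op$. Put
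\[
\fl=\fq\cap\fq^\op,\qquad
\fr=\fn_0\oplus\bigoplus_{\beta\neq0}(\fl\cap\fg_\beta).
\]
Then $\fl=\fa\oplus\fr$. Since $\fe\subseteq\fq$, we have $\fq=\fe+\fl$, and so
$\fg=\ff+\fl+\fe$.

\begin{proposition}\label{chev}
We have $\fr=0$. Consequently $\fh=\fa$, $\fn^+=\fe$, $\fn^-=\ff$, and $[e_i,f_j]=0$
for $i\neq j$.
\end{proposition}
\begin{pf}
We show that $\fr$ is an ideal of $\fg$. Lemma \ref{tri} gives
$[\fl,\fl]\subseteq\fr$. It remains to prove that $[\fs_i,x]\subseteq\fr$ for every
$i$ and every weight vector $x\in\fr$.

By Lemma \ref{parab}(ii), $x$ acts on $F_i$ as a multiple of $e_i$. It also kills
$v^*$, whereas $\langle v^*,e_if_iv\rangle\neq0$. So $x\in\fk_i$. By symmetry
$x\in\fk_i^\op$. Hence
\[
[\fs_i,x]\subseteq\fk_i\cap\fk_i^\op\subseteq\fl .
\]
If $x\notin\fg_{(\alpha_i)}$, then $[\fs_i,x]$ has no component of weight $0$, and so
lies in $\fr$. If $x\in\fg_{(\alpha_i)}$, then $x$ lies in the radical of this
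algebra, because it kills $F_i$. The elements of $[\fs_i,x]$ then act nilpotently on
every finite dimensional $\fg_{(\alpha_i)}$-module. So those of weight $0$ lie in
$\fn_0$. In both cases $[\fs_i,x]\subseteq\fr$.

The ideal $\fr$ kills $v$, and hence kills $C$. But $C$ is nontrivial, since $V_1$
is, and so it is faithful. Thus $\fr=0$ and $\fg=\ff\oplus\fa\oplus\fe$. Finally, let
$i\neq j$. The element $[e_i,f_j]$ lies in $\fq+\C f_j$ and in $\fq^\op+\C e_i$. Its
weight $\alpha_i-\alpha_j$ differs from $-\alpha_j$, $\alpha_i$ and $0$. So it lies
in $\fr$.
\end{pf}

\section{The classification and its consequences}

\begin{theorem}\label{main}
Let $L$ be a finitely generated graded-simple Lie algebra. Then $L$ is integrable if
and only if it is isomorphic to one of the following:

(a) $\cL(A)$, where $A$ is an indecomposable generalized Cartan matrix;

(b) $S_n$ with $n\geq3$, or $H_{2m}$ with $m\geq1$.

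\noindent If $L$ is integrable and two-sided, then it is of type (a). In that case
the isomorphism can be chosen so that the Chevalley generators are homogeneous, with
$\deg e_i=-\deg f_i\geq0$.
\end{theorem}
\begin{pf}
The algebras listed are integrable, by \S2 and the Appendix. Assume that $L$ is
integrable.

\medskip\noindent{\it Case 1: $L$ is finite dimensional.} The radical of $L$ is
graded, so $L$ is semisimple. Its simple ideals are graded, so $L$ is simple and of
type (a).

\medskip\noindent{\it Case 2: $L$ is infinite dimensional and not two-sided.} After
reversing the grading if necessary, $L_{<0}$ is finite dimensional. It is nonzero,
since otherwise every $L_{\geq n}$ would be an ideal. If $x\in L_n$ with $n\geq0$
satisfies $U(L_{<0})x\subseteq L_{\geq0}$, then $x$ generates an ideal contained in
$L_{\geq0}$, and so $x=0$. Hence $L_n$ embeds in
$\bigoplus_{j<0}\Hom(U(L_{<0})_{j-n},L_j)$, and $\dim L_n$ is bounded by a polynomial
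in $n$.

Mathieu's theorem \cite{M} states that a graded-simple Lie algebra of polynomial
growth is isomorphic to a finite dimensional simple Lie algebra, a (possibly
twisted) loop algebra, the Witt algebra $\Der\C[t^{\pm1}]$, or one of $W_n$, $S_n$,
$H_{2m}$, $K_{2m+1}$. By the Appendix, the Witt algebra, $W_n$ and $K_{2m+1}$ are not
integrable. The others are on our list.

\medskip\noindent{\it Case 3: $L$ is two-sided.} We apply Proposition \ref{chev},
keeping the names $e_i,f_i,h_i$ for the images of these elements in $L$. The algebra
$L$ is generated by its root spaces, hence by the $e_i$ and the $f_i$. With
$a_{ij}=\alpha_j(h_i)$ we have
\[
[e_i,f_j]=\delta_{ij}h_i,\quad [h_i,h_j]=0,\quad [h_i,e_j]=a_{ij}e_j,\quad
[h_i,f_j]=-a_{ij}f_j .
\]
No $e_i$ lies in the subalgebra generated by the other $e_j$, because these commute
with $f_i$. Since $\fn^+$ is finitely generated, $I$ is finite.

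Let $i\neq j$. Then $e_j$ is a lowest weight vector of a finite dimensional
$\fs_i$-module. So $a_{ij}$ is a nonpositive integer, and it is zero exactly when
$[e_i,e_j]=0$. Thus $A=(a_{ij})$ is a generalized Cartan matrix. It is
indecomposable, since $L$ has no nonzero proper $T$-stable ideal.

Let $\tilde\fg'$ be the Lie algebra defined by the relations displayed above. Then
$\fg'(A)$ is the quotient of $\tilde\fg'$ by the sum of two ideals, which are graded
by the root lattice and lie in the positive and in the negative part
\cite[\S\S1.2--1.5]{K2}. Their images in $L$ are proper $T$-stable ideals, so they
vanish. As $L$ has no centre, we get a surjection $\cL(A)\to L$.

The kernel $K$ of this map is graded, where $e_i$ has degree $\alpha_i(d)>0$. Its
component of degree $0$ is zero, because the span of the $h_i$ in $\cL(A)$ acts
faithfully on the span of the $e_i$. An element of $K$ of least positive degree would
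commute with all the $f_i$, and is therefore zero by \cite[Lemma 1.5]{K2}. The
negative degrees are treated in the same way. So $L\simeq\cL(A)$.

For the original grading, $e_i$ and $f_i$ have degrees $\pm\alpha_i(d_0)$. We have
$\alpha_i(d_0)\geq0$ by the choice of $d$ in \S3.
\end{pf}

\begin{corollary}\label{irr}
Let $L$ be a finitely generated graded-simple Lie algebra with $L_0\neq0$. Then
$\Aut(L)$ acts irreducibly on $L$ if and only if $L$ is one of the algebras of
Theorem \ref{main}.
\end{corollary}
\begin{pf}
The span of the locally finite elements is stable under $\Aut(L)$ and contains $L_0$.
So if the action is irreducible, then $L$ is integrable. Conversely, let $L$ be
integrable. An $\Aut(L)$-stable subspace is graded, and it is stable under $\ad x$ for
every locally finite $x$. It is thus a graded ideal.
\end{pf}

We turn to gradings by $\Z^n$, such as that of the toroidal algebra
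$\fs\otimes\C[t_1^{\pm1},\dots,t_n^{\pm1}]$ of a finite dimensional simple Lie algebra
$\fs$. Let $L$ be a finitely generated $\Z^n$-graded Lie algebra with finite
dimensional components, which is graded-simple for this grading. Its centroid $R$ is
commutative and graded. The nonzero homogeneous elements of $R$ are invertible, and
$R_0=\C$. So $R$ is the group algebra of a subgroup $\Gamma\subseteq\Z^n$. The next
proof uses the loop construction of \cite{ABFP}, from which the case of $\Gamma$ of
rank $n$ is known.

\begin{corollary}\label{multi}
Assume that $L$ is integrable and that $\Gamma$ has rank at least $n-1$. Then $L$ is a
multiloop algebra
\[
L\simeq\bigoplus_{\lambda\in\Z^n}\bar L_{\lambda+\Gamma}\otimes t^\lambda
\]
of a $\Z^n/\Gamma$-graded Lie algebra $\bar L$, where $\bar L$ is isomorphic to $S_l$,
to $H_{2m}$, or to $\cL(A)$ with $A$ of finite or indefinite type.
\end{corollary}
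\begin{pf}
Let $\fm$ be a maximal ideal of $R$, and put $\bar L=L/\fm L$. The $R$-module $L$ is
free on homogeneous elements. So $L_\lambda$ maps bijectively onto
$\bar L_{\lambda+\Gamma}$, which gives the displayed isomorphism. The algebra $\bar L$
is finitely generated, integrable, and graded-simple for $\Z^n/\Gamma$. Homogeneous
elements of its centroid lift to homogeneous elements of $R$. Hence its centroid is
$\C$.

Grade $\bar L$ by a homomorphism $\Z^n/\Gamma\to\Z$ with finite kernel, and choose a
maximal $\Z$-graded ideal. This ideal has finitely many conjugates under
$\Hom(\Z^n/\Gamma,\C^\times)$, and their intersection is zero. As $\bar L$ is perfect,
it is the direct product of the corresponding graded-simple quotients. There is only
one factor, because the centroid is $\C$. So Theorem \ref{main} applies to $\bar L$.
The affine case is excluded, since loop algebras have a larger centroid.
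\end{pf}

\begin{remark}{\rm
Finite generation was used in Lemmas \ref{window}, \ref{class} and \ref{cross}, and it
is what makes the matrix $A$ finite. We make no claim without this hypothesis. The
analogue of Theorem \ref{main} for Lie superalgebras is not treated here either. Nor is
the case of Corollary \ref{multi} in which $\Gamma$ has smaller rank, where matrix
algebras over quantum tori provide further examples.}
\end{remark}

\section*{Appendix: Locally finite elements of the Cartan type algebras}

Let $\mathcal O=\C[x_1,\dots,x_n]$ and $\partial_i=\partial/\partial x_i$. We use the
following fact.

\medskip
{\it Let $X\in W_n$ and $\phi\in\mathcal O$. If the operator $X-\phi$ is locally finite
on $\mathcal O$, then $\phi$ is constant.}
\medskip

To see this, put $P_t=\exp t(X-\phi)$. For $f,g\in\mathcal O$, both $P_t(1)P_t(fg)$ and
$P_t(f)P_t(g)$ solve the equation $u'=(X-2\phi)u$ with $u(0)=fg$. So they have the same
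Taylor series in $t$, and are equal. Fix $t$, and choose $f=g$ with $P_t(f)=1$. Then
$P_t(1)$ is a unit of $\mathcal O$, hence a constant. Differentiating at $t=0$ shows
that $\phi$ is constant.

\medskip\noindent{\it Case 1: $W_n$.} If $X\in W_n$ is locally finite, then it acts
locally finitely on $\bigwedge^n_{\mathcal O}W_n\simeq\mathcal O$. This action is given
by $X-\dv X$, so $\dv X$ is constant. Thus $W_n$ is not integrable.

\medskip\noindent{\it Case 2: $K_{2m+1}$.} Let $\theta$ be the contact form. The Lie
derivative of $\theta$ along $X\in K_{2m+1}$ is $\phi_X\theta$ for some
$\phi_X\in\mathcal O$. The bijection $X'\mapsto\theta(X')$ from $K_{2m+1}$ to
$\mathcal O$ turns $\ad X$ into $X-\phi_X$. So $\phi_X$ is constant whenever $X$ is
locally finite. Not every $\phi_X$ is constant, so $K_{2m+1}$ is not integrable.

\medskip\noindent{\it Case 3: $S_n$ and $H_{2m}$.} Choose the coordinates so that $x_1$
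and $x_2$ are conjugate in the symplectic case. The fields $x_2^j\partial_1$, $j\geq0$,
lie in these algebras and are locally nilpotent. The homogeneous fields of a given
degree form an irreducible module for $\mathrm{SL}_n$, respectively $\mathrm{Sp}_{2m}$.
So the conjugates of the $x_2^j\partial_1$ span the algebra, and it is integrable.

\medskip\noindent{\it Case 4: the Witt algebra.} If the highest component of a locally
finite element has positive degree, then that component is locally nilpotent. The same
holds for a lowest component of negative degree. No field $t^{j+1}\,d/dt$ is locally
nilpotent. So the locally finite elements are the multiples of $t\,d/dt$, and the Witt
algebra is not integrable.

\end{document}
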